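\documentclass{amsart}

\usepackage{amsmath}
\usepackage{amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{fact}[thm]{Fact}
\newtheorem{defn}[thm]{Definition}

\def \Z {\mathbb Z}
\def \R {\mathbb R}
\def \T {\mathbb T}
\def \P {\mathbb P}
\def \E {\mathbb E}
\def \A {\mathcal A}
\def \B {\mathcal B}
\def \K {\mathcal K}
\def \LL {\mathcal L}
\def \eps {\varepsilon}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\hgt}{ht}

\numberwithin{equation}{section}

\title[Host's theorem at every point]{Strictly ergodic $\times a$-invariant sets all of whose points are normal in every independent base}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{document}

\begin{abstract}
Host's theorem says that almost every point for an ergodic $\times a$-invariant measure of positive entropy is normal in each base $b$ multiplicatively independent of $a$. In entropy zero, a recent theorem of Hochman gives almost every point a dense $\times b$-orbit. Both results leave an exceptional set.

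In this note we show that the exceptional set can be empty, in any isomorphism class, including those of entropy zero. More precisely, every non-atomic ergodic automorphism of entropy less than $\log a$ has a strictly ergodic model on $a$ symbols for which the corresponding set $X$ of real numbers has the following property. For every integer $b$ independent of $a$ and every continuous function $f$ on the circle,
$$
\sup_{x\in X}\Bigl|\frac1n\sum_{j=1}^{n}f(b^jx)-\int_0^1 f(t)\,dt\Bigr|\longrightarrow0 .
$$
Every point of $X$ also has a normal continued fraction.

In particular, there are infinite minimal $\times a$-invariant sets, of any dimension in $[0,1)$, which meet no proper closed $\times b$-invariant set and contain no badly approximable number. Furstenberg's conjecture on orbit closures holds at all of their points.
\end{abstract}

\maketitle

\section{Preliminaries}

Let $a\ge2$ be an integer, fixed throughout, and let $\Lambda=\{0,\dots,a-1\}$. We identify the circle $\T=\R/\Z$ with $[0,1)$ and write $e(t)=\exp(2\pi it)$. For an integer $b\ge2$ we put $T_bx=bx \bmod 1$. A \emph{$b$-set} is a nonempty closed set $X\subset\T$ with $T_bX\subset X$; it is \emph{proper} if $X\neq\T$. A number $x$ is \emph{normal in base $b$} if its $T_b$-orbit is equidistributed. A real number $\beta>1$ is \emph{independent of $a$} if $\log\beta/\log a$ is irrational.

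Our subshifts are two-sided, over the alphabet $\Lambda$, and $\sigma$ denotes the shift. A system is \emph{strictly ergodic} if it is minimal and has exactly one invariant probability measure. A \emph{code} is a continuous map commuting with $\sigma$. A \emph{window} is a finite interval of integers. A set of integers is \emph{$\ell$-separated} if its distinct elements differ by at least $\ell$.

For a block $B\in\Lambda^n$ and a sequence $z\in\Lambda^\Z$ we set
$$
[B]=\sum_{i=1}^nB_ia^{-i},\qquad [z]=\sum_{i=1}^\infty z_ia^{-i}.
$$
If $\Sigma$ is an infinite strictly ergodic subshift, then $[\Sigma]=\{[z]:z\in\Sigma\}$ consists of irrational numbers. It is an infinite strictly ergodic $a$-set whose natural extension is $\Sigma$. Its Hausdorff dimension is $h_{\rm top}(\Sigma)/\log a$ (see \cite{F67}).

Let $\LL=\mathrm{SL}_2(\R)/\mathrm{SL}_2(\Z)$ be the space of unimodular lattices in the plane, with its invariant probability measure $\vol$. We write
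\begin{equation}\label{comm}
g_t=\begin{pmatrix}a^{t/2}&0\\0&a^{-t/2}\end{pmatrix},\quad
u_x=\begin{pmatrix}1&x\\0&1\end{pmatrix},\quad\text{so that}\quad g_tu_x=u_{a^tx}\,g_t .
\end{equation}

\begin{defn}\label{def1}
Let $X\subset[0,1]$ and $\beta>1$. We call $X$ \emph{uniformly $\beta$-normal} if, for every continuous function $f$ on $\T$,
$$
\frac1n\sum_{j=1}^nf(\beta^jx \bmod 1)\longrightarrow\int_0^1f(t)\,dt\quad\text{uniformly in }x\in X.
$$
We call $X$ \emph{uniformly generic} if, for every $f\in C_c(\LL)$,
$$
\frac1n\int_0^nf(g_tu_x\Z^2)\,dt\longrightarrow\int f\,d\vol\quad\text{uniformly in }x\in X.
$$
\end{defn}

For non-integer $\beta$ the first notion concerns the fractional parts of $\beta^jx$, not $\beta$-expansions. The second is related to continued fractions. A number is \emph{continued fraction normal} if its orbit under the Gauss map is equidistributed for the Gauss measure. Such a number has unbounded partial quotients, so it is not badly approximable. Simmons and Weiss \cite[Theorem 13.1]{SW} proved that if $x\in(0,1)$ and the orbit $(g_tu_x\Z^2)_{t\ge0}$ is equidistributed for $\vol$, then $x$ is continued fraction normal. (The sign convention for $u_x$ is immaterial, as one sees by reflecting the plane in a coordinate axis.)

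\section{The main result}

Following work of Cassels \cite{Ca} and Schmidt \cite{Sc} on Cantor measures, Host \cite{Host} proved the next theorem for coprime bases. It was extended by Lindenstrauss \cite{Li} and, to the generality stated here, by Hochman and Shmerkin \cite{HS}.

\begin{thm}\label{thm1}
Let $b\ge2$ be an integer independent of $a$, and let $\mu$ be an ergodic $T_a$-invariant measure of positive entropy. Then $\mu$-almost every point is normal in base $b$.
\end{thm}

For non-atomic ergodic measures of entropy zero, Hochman \cite{H26} has recently shown that almost every point has a dense $T_b$-orbit. For continued fractions, almost sure normality is known for self-similar measures \cite{SW}; see also the earlier paper \cite{EFS}.

The problem we address is whether these statements can hold at \emph{every} point of a nontrivial closed invariant set. The answer is yes, and the isomorphism class of the system may be prescribed.

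\begin{thm}\label{thm2}
Let $\B$ be a countable set of real numbers greater than $1$, each independent of $a$. Every ergodic automorphism of a non-atomic standard probability space, of entropy less than $\log a$, is isomorphic to a strictly ergodic subshift $\Sigma\subset\Lambda^\Z$ such that $[\Sigma]$ is uniformly generic and uniformly $\beta$-normal for every $\beta\in\B$.
\end{thm}

Neither assumption on the automorphism can be dropped: periodic systems give rational points, and entropy $\log a$ forces $[\Sigma]$ to be the whole circle. In fact, an arbitrarily small change of any infinite strictly ergodic subshift is enough.

\begin{thm}\label{thm3}
Let $\B$ be as above, let $Y\subset\Lambda^\Z$ be an infinite strictly ergodic subshift and let $0<\eta_0\le1$. There exist a strictly ergodic subshift $\Sigma\subset\Lambda^\Z$ and a code $\pi$ from $\Sigma$ onto $Y$ such that:
\begin{enumerate}
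\item $\pi$ is an isomorphism of the measure preserving systems;
\item every $z\in\Sigma$ differs from $\pi(z)$ on a set of upper Banach density at most $\eta_0$;
\item $[\Sigma]$ is uniformly generic and uniformly $\beta$-normal for every $\beta\in\B$.
\end{enumerate}
\end{thm}

Apply Theorem \ref{thm2} to a Bernoulli shift of entropy $s\log a$, or to an irrational rotation if $s=0$, and let $\B$ consist of all integers independent of $a$. By the variational principle, $h_{\rm top}(\Sigma)=s\log a$. This gives the following.

\begin{cor}\label{cor}
For every $s\in[0,1)$ there is an infinite strictly ergodic $a$-set $X$ of Hausdorff dimension $s$, all of whose points are continued fraction normal and normal in every integer base $b$ independent of $a$. In particular, $X$ contains no badly approximable number, and it is disjoint from every proper $b$-set for every such $b$.
\end{cor}

The interest of the problem comes from a conjecture of Furstenberg \cite{F70}. It says that if $b$ is independent of $a$ and $X$ is an $a$-set, then every irrational $x\in X$ satisfies
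\begin{equation}\label{fur}
\dim\overline{\{T_b^jx:j\ge0\}}\ge1-\dim X .
\end{equation}
By the theorems of Shmerkin \cite{Sh} and Wu \cite{Wu}, the exceptions form a set of dimension zero, which says nothing when $\dim X=0$. In an infinite minimal $a$-set, \eqref{fur} holds on a dense $G_\delta$ subset \cite{H26}. Corollary \ref{cor} provides infinite minimal $a$-sets of every possible dimension in which \eqref{fur} holds at all points. We know of no earlier example of this kind. We also know of no earlier non-atomic invariant measure of entropy zero for which the conclusion of Theorem \ref{thm1} had been proved.

The classical examples point the other way. In a missing digit Cantor set of positive dimension, the numbers with non-dense $T_b$-orbit have full dimension \cite{BBFKW}, and so do the badly approximable numbers \cite{KW}. One might therefore expect one of the following statements to hold:
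\begin{enumerate}
\item every $a$-set of dimension close enough to $1$ meets some proper $b$-set;
\item every $a$-set of dimension close enough to $1$ contains a badly approximable number;
\item every minimal $a$-set contains a point that is not normal in base $b$.
\end{enumerate}
By Corollary \ref{cor} all three are false.

Our sets are constructed for the purpose, and the method says nothing about an $a$-set given in advance. Furstenberg's conjecture remains open. So does the question, raised by Becher and Lew Deveali \cite{BL}, whether a Sturmian number in base $2$ can be normal in an odd base.

The closest earlier result of the form ``uniformly on a strictly ergodic subshift'' is due to Downarowicz and Serafin \cite{DS}, for correlations with a fixed sequence such as the M\"obius function. We use their technique of a sequence of tests on blocks, each responsible for one range of lengths and each failed with exponentially small probability. In our setting the contribution of a piece of a block depends on all digits before it, so good blocks cannot be freely concatenated. Instead, at each level we randomize a sparse progression of digits, and we make the outcome stable under the changes made at all later levels.

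\section{The proofs}

We begin by recording the outside results that we need. The first is Krieger's theorem \cite{Kr} (see also \cite{DGS}).

\begin{thm}\label{krieger}
Every ergodic automorphism of a non-atomic standard probability space, of entropy less than $\log a$, is isomorphic to a strictly ergodic subshift of $\Lambda^\Z$.
\end{thm}

This subshift is infinite, so Theorem \ref{thm2} follows from Theorem \ref{thm3}. The second result is a qualitative form of \cite[Theorem B]{BHZ}, due to B\'enard, He and Zhang. It is used only for uniform genericity.

\begin{thm}\label{bhz}
Let $\lambda$ be a probability measure on $\R$ such that $\lambda=\sum_ip_i(\psi_i)_*\lambda$, for finitely many weights $p_i>0$ and invertible affine maps $\psi_i$ without a common fixed point. Then, for every $f\in C_c^\infty(\LL)$,
$$
\int f(g_tu_sw)\,d\lambda(s)\longrightarrow\int f\,d\vol\qquad(t\to\infty),
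$$
uniformly for $w$ in compact subsets of $\LL$.
\end{thm}

The third is the Lov\'asz local lemma \cite[Lemma 5.1.1]{AS}. Suppose that each of finitely many events $E$ is determined by a set of variables from an independent family. Write $E'\sim E$ if $E'\ne E$ and their sets of variables meet. If there are numbers $x_E\in[0,1)$ with $\P(E)\le x_E\prod_{E'\sim E}(1-x_{E'})$ for all $E$, then with positive probability none of the events occurs.

Finally, we use the Azuma--Hoeffding inequality in the following form. Let $D_1,\dots,D_J$ be complex random variables with $|D_j|\le2A$ and $\E(D_j\,|\,D_1,\dots,D_{j-Q})=0$ for all $j$. Then
\begin{equation}\label{azuma}
\P\Bigl(\Bigl|\sum_{j=1}^JD_j\Bigr|>\eps J\Bigr)\le4Q\exp\Bigl(-\frac{\eps^2J}{32Q^2A^2}\Bigr).
\end{equation}
This follows by treating separately the real and imaginary parts along each residue class modulo $Q$.

\medskip
A \emph{test} is a sequence $F=(F_n)_{n\ge1}$ of functions on $[0,1]$ of one of two types.
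\begin{enumerate}
\item[(I)] For $\beta\in\B$ and an integer $\omega\ne0$, put $\theta=\log_a\beta$, $J=\lceil n/\theta\rceil$ and
$$
F_n(x)=\frac1J\sum_{j=1}^Je(\omega\beta^jx).
$$
\item[(II)] Fix once and for all a countable subset of $C_c^\infty(\LL)$ that is dense in $C_c(\LL)$ in the uniform norm. For $f$ in this subset, put
$$
F_n(x)=\frac1n\int_0^nf(g_tu_x\Z^2)\,dt-\int f\,d\vol .
$$
\end{enumerate}
There are countably many tests. As $J$ has bounded increments, uniform approximation shows that assertion (3) of Theorem \ref{thm3} follows once $F_n\to0$ uniformly on $[\Sigma]$ for every test $F$. Summing a geometric series in case (I), and using \eqref{comm} in case (II), we find a constant $C_F$ such that
\begin{equation}\label{cont}
|F_n(x)-F_n(x')|\le C_F/n\quad\text{whenever }|x-x'|\le a^{-n}.
\end{equation}

\begin{defn}
A set $G\subset\{1,\dots,n\}$ is an \emph{$\ell$-grid} if $\{1,\dots,n\}$ can be split into two intervals, called \emph{pieces}, on each of which $G$ coincides with a residue class modulo $\ell$. One piece may be empty. A \emph{random block over $G$} is a block $B\in\Lambda^n$ whose symbols at the positions $p\in G$ are independent and uniformly distributed on $\Lambda$, while all other symbols are fixed.
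\end{defn}

An $\ell$-grid meets every window of length $2\ell$ contained in $\{1,\dots,n\}$. For a random block $B$ over $G$, with random symbols $\xi_p$, we write
$$
x=[B]=x_0+\sum_{p\in G}\xi_pa^{-p},\qquad x_i=x_0+\sum_{p\in G,\ p\le i}\xi_pa^{-p},\qquad w_i=g_iu_{x_i}\Z^2 .
$$
Here $x_0\in[0,1)$ collects all the fixed symbols. Let $\A_i$ be the $\sigma$-algebra generated by the $\xi_p$ with $p\le i$; it is trivial for $i\le0$. By \eqref{comm}, for $0\le i\le i'\le n$ we have
\begin{equation}\label{step}
w_{i'}=g_{i'-i}u_sw_i,\quad\text{where}\quad s=\sum_{p\in G,\ i<p\le i'}\xi_pa^{i-p}\in[0,1),
\end{equation}
and $s$ is independent of $\A_i$.

In the next two lemmas it is essential that the constants, and the meaning of ``large $n$'', depend neither on the grid nor on the fixed symbols. The first lemma is a drift argument of the kind introduced by Eskin and Margulis \cite{EM}.

\begin{lem}\label{cusp}
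For every $\ell\ge1$ and $\eps>0$ there are a compact set $\K\subset\LL$ and $c>0$ such that, for all large $n$ and every random block of length $n$ over an $\ell$-grid,
$$
\P\bigl(\#\{0\le i<n:w_i\notin\K\}>\eps n\bigr)\le e^{-cn}.
$$
\end{lem}

\begin{proof}
For $w\in\LL$ let $\hgt(w)=\max\{0,-\log_a\|v\|\}$, where $v$ is a shortest nonzero vector of $w$. By Mahler's criterion the sublevel sets of $\hgt$ are compact. Let $q\ge3$ be an integer to be chosen, and put $H=2q+1$. For $0\le t\le4q$ and $s\in[0,1]$, the matrix $g_tu_s$ and its inverse have norm at most $a^H$. Hence $g_tu_s$ changes $\hgt$ by at most $H$.

Consider \eqref{step} with $i'=i+4q\le n$. At least $\lfloor q/2\ell\rfloor$ of the first $q$ digits of $s$ are random. So $s$ lies in any given interval of length at most $a^{-q}$ with probability at most $\gamma=2a^{-\lfloor q/2\ell\rfloor}$.

Let $v=(v_1,v_2)$ be a unit vector. If $|v_2|\le\frac14$, then $|v_1+sv_2|\ge\frac12$. Otherwise, the inequality $|v_1+sv_2|<a^{-q}/8$ confines $s$ to an interval of length less than $a^{-q}$. Thus, with probability at least $1-\gamma$,
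$$
\|g_{4q}u_sv\|\ge a^{2q}|v_1+sv_2|\ge a^{q-3}.
$$
It follows that $\E\log_a\|g_{4q}u_sv\|\ge(1-\gamma)(q-3)-\gamma H$. We fix $q$, depending only on $\ell$, so large that the right hand side is at least $1$.

Put $\Delta=\hgt(w_{i+4q})-\hgt(w_i)$, so that $|\Delta|\le H$. Suppose that $\hgt(w_i)>H$. Then the image of a shortest vector of $w_i$ is a primitive vector of $w_{i+4q}$ of length less than $1$. By unimodularity it is again a shortest vector. Therefore $\E(\Delta\,|\,\A_i)\le-1$ on the event $\{\hgt(w_i)>H\}$. Let $\delta=1/(2H^2)$ and $\kappa=1-\delta/2$. Since $e^y\le1+y+y^2$ for $|y|\le1$, we get $\E(e^{\delta\Delta}\,|\,\A_i)\le\kappa$ on the same event.

Let $k_0=\lfloor n/4q\rfloor$ and $V_k=\exp(\delta\hgt(w_{4qk}))$. We have shown that
$$
\E(V_{k+1}\,|\,\A_{4qk})\le\kappa V_k+C_0\qquad(k<k_0),
$$
where $C_0=e^{2\delta H}$. Also $V_0\le e^\delta$, because $x_0\in[0,1)$. Take $\Gamma\ge e^\delta$, and put $U_k=V_k+\Gamma$ and $\kappa'=(1+\kappa)/2$. Then
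$$
\E(U_{k+1}\,|\,\A_{4qk})\le
\begin{cases}
(1+C_0/\Gamma)\,U_k&\text{always},\\
\kappa'(1+C_0/\Gamma)\,U_k&\text{if }V_k\ge\Gamma .
\end{cases}
$$
Let $\mathsf N$ be the number of $k<k_0$ with $V_k\ge\Gamma$. Iterating the last inequality gives
$$
\E\bigl(U_{k_0}(\kappa')^{-\mathsf N}\bigr)\le2\Gamma(1+C_0/\Gamma)^{k_0}.
$$
As $U_{k_0}\ge\Gamma$, Markov's inequality yields
$$
\P(\mathsf N\ge\eps k_0/2)\le2\bigl((\kappa')^{\eps/2}(1+C_0/\Gamma)\bigr)^{k_0}.
$$
We fix $\Gamma$ so large that the base of this power is less than $1$, and we set $\K=\{\hgt\le\delta^{-1}\log\Gamma+H\}$. If $k<k_0$ and $V_k<\Gamma$, then $w_i\in\K$ for $4qk\le i<4q(k+1)$. So at most $4q(\mathsf N+1)$ indices $i<n$ have $w_i\notin\K$, and the lemma follows.
\end{proof}

The next lemma is a large deviation estimate for the tests. Its case (I) follows the scheme of Hochman's proof of Host's theorem \cite{H22}.

\begin{lem}\label{ld}
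For every test $F$, every $\ell\ge1$ and every $\eps>0$ there is $c>0$ such that, for all large $n$ and every random block $B$ of length $n$ over an $\ell$-grid,
$$
\P\bigl(|F_n([B])|>\eps\bigr)\le e^{-cn}.
$$
\end{lem}

\begin{proof}
It suffices to prove this with the threshold $\eps$ replaced by a multiple of $\eps$ depending only on $F$. In both cases we write $F_n(x)=\frac1J\sum_{j=1}^JZ_j$, and we attach a position $i_j$ to the $j$th term. In case (I), $Z_j=e(\omega\beta^jx)$ and $i_j=\lfloor j\theta\rfloor$. In case (II), $J=n$, $i_j=j$ and $Z_j=\tilde f(g_ju_x\Z^2)$, where
$$
\tilde f(w)=\int_0^1f(g_{-t}w)\,dt-\int f\,d\vol .
$$
There is a constant $A$, depending only on $F$, such that $|Z_j|\le A$ and $Z_j$ is a Lipschitz function of $x$ with constant $Aa^{i_j}$. In case (II) we also require $|\tilde f|\le A$ and $|\tilde f(u_sw)-\tilde f(w)|\le A|s|$ for all $s$ and $w$.

Let $M$ be an integer with $Aa^{-M}\le\eps$, to be enlarged below. Given $\A_i$, the number $x$ varies in an interval of length at most $a^{-i}$. Hence $|Z_j-\E(Z_j\,|\,\A_{i_j+M})|\le\eps$. The variables
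$$
D_j=\E(Z_j\,|\,\A_{i_j+M})-\E(Z_j\,|\,\A_{i_j-M})
$$
satisfy the assumptions of \eqref{azuma} for any $Q$ such that $i_j-i_{j-Q}\ge2M$ for all $j>Q$. Such a $Q$ can be chosen independently of $n$. Therefore, outside an event of probability exponentially small in $n$,
\begin{equation}\label{red}
|F_n(x)|\le2\eps+\frac1J\sum_{j=1}^J\bigl|\E(Z_j\,|\,\A_{i_j-M})\bigr| .
\end{equation}
Call $j$ \emph{regular} if the window $(i_j-M,i_j+M]$ lies in one piece of the grid. The number of irregular $j$ is bounded in terms of $M$ and $F$. For large $n$ they contribute less than $\eps$ to \eqref{red}. It remains to estimate the regular terms.

\smallskip
\emph{Case} (I). Let $\chi(t)=\frac1a\sum_{d\in\Lambda}e(dt)$. By independence,
$$
\bigl|\E(Z_j\,|\,\A_{i_j-M})\bigr|=\prod_{p\in G,\ p>i_j-M}|\chi(\omega\beta^ja^{-p})| .
$$
We keep only the factors with $p\le i_j$. Let $\tau_j$ be the fractional part of $j\theta$. Then $\beta^ja^{-p}=a^{\tau_j+v}$ with $v=i_j-p$. For regular $j$, the number $v$ runs over a residue class modulo $\ell$ in $[0,M)$. So the product is at most $\Pi_M(\tau_j)$, where
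$$
\Pi_M(\tau)=\max_{0\le\rho<\ell}\ \prod_{\substack{0\le v<M\\ v\equiv\rho\ (\mathrm{mod}\ \ell)}}|\chi(\omega a^{\tau+v})| .
$$
By Borel's theorem, for almost every $\tau\in[0,1]$ all the numbers $\omega a^{\tau+\rho}$ are normal in base $a^\ell$. The function $|\chi|$ is continuous, $1$-periodic and less than $1$ off the integers. Hence $\Pi_M(\tau)\to0$ almost everywhere, and we may choose $M$ with $\int_0^1\Pi_M<\eps$.

Since $\theta$ is irrational, the sequence $(\tau_j)$ is equidistributed in $[0,1]$. The function $\Pi_M$ is continuous on $[0,1]$, so $\frac1J\sum_{j\le J}\Pi_M(\tau_j)<\eps$ for large $n$. Thus the right hand side of \eqref{red} is at most $4\eps$.

\smallskip
\emph{Case} (II). Let $\K$ be given by Lemma \ref{cusp}. For $1\le\rho\le\ell$ let $\lambda_\rho$ be the law of $\sum_{k\ge0}\xi'_ka^{-\rho-k\ell}$, where the $\xi'_k$ are independent and uniform on $\Lambda$. This measure satisfies the assumptions of Theorem \ref{bhz} with the maps $t\mapsto a^{-\ell}t+da^{-\rho}$, $d\in\Lambda$. Up to an additive constant, $\tilde f$ belongs to $C_c^\infty(\LL)$, and its integral is zero. We can therefore choose $M$ such that
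$$
\Bigl|\int\tilde f(g_Mu_sw)\,d\lambda_\rho(s)\Bigr|\le\eps\qquad(w\in\K,\ 1\le\rho\le\ell).
$$

Let $j$ be regular and $i=j-M$. As in \eqref{step}, we have $Z_j=\tilde f(g_Mu_sw_i)$, where now $s=\sum_{p\in G,\,p>i}\xi_pa^{i-p}$. The first $2M$ digits of $s$ have the same law as those of a variable $s'$ with law $\lambda_\rho$, for a suitable $\rho$. We couple the two so that $|s-s'|\le a^{-2M}$. By \eqref{comm}, replacing $s$ by $s'$ changes $Z_j$ by at most $Aa^{-M}\le\eps$. Hence $|\E(Z_j\,|\,\A_{j-M})|\le2\eps$ whenever $w_{j-M}\in\K$. By Lemma \ref{cusp}, outside a further event of exponentially small probability, the right hand side of \eqref{red} is at most $(5+A)\eps$.
\end{proof}

We can now carry out the construction.

\begin{proof}[Proof of Theorem \ref{thm3}]
We first describe a way of inserting a free digit into a point of $Y$ without losing information. It is a standard marker device.

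Since $Y$ is infinite and minimal, it omits the block $0^r$ for large $r$, and $h_{\rm top}(Y)<\log a$. Fix $r\ge2$ such that $0^r$ does not occur in $Y$ and $(1-\frac1r)\log a>h_{\rm top}(Y)$. At least $a^{n(1-1/r)}$ blocks of length $n$ avoid $0^r$, as one sees by putting the symbol $1$ at every $r$th place. So for a large integer $L$ there is an injection $\iota$ from the blocks of length $L$ occurring in $Y$ into the blocks of length $L-r-5$ that avoid $0^r$.

Let $y\in Y$, $p\in\Z$ and $d\in\Lambda$. To \emph{patch $y$ at $p$ with the digit $d$} means to replace the block $C=y_{p-1}\dots y_{p+L-2}$ by the block
$$
1\,d\,1\,0^r\,1\,\iota(C)\,1
$$
of the same length $L$. The digit $d$ then stands at position $p$.

Suppose that $z$ is obtained by patching $y$ at all points of an $L$-separated set, with arbitrary digits. The patches are disjoint, and each begins and ends with $1$. Hence $0^r$ occurs in $z$ exactly once in each patch and nowhere else. The patches can thus be located and undone by a local rule. In other words, there is a code $\pi:\Lambda^\Z\to\Lambda^\Z$ such that $\pi(z)=y$ for all such $y$ and $z$.

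\medskip
Next we choose the parameters. Enumerate the tests as $F^{(1)},F^{(2)},\dots$. A block $B$ of length $n$ is \emph{$k$-bad} if $|F^{(i)}_n([B])|>1/k$ for some $i\le k$. Given a number $\eta_k>0$, we say that $B$ is \emph{$k$-safe} if no block that differs from $B$ in at most $\eta_kn$ places is $k$-bad.

Put $\ell_0=L$ and $N_0=\lceil16L/\eta_0\rceil$, with $\eta_0$ as in the statement. For $k\ge1$ we choose, in this order, an integer $\ell_k$, numbers $c_k>0$ and $0<\eta_k\le1/k$, and an integer $N_k>N_{k-1}$, such that:
\begin{enumerate}
\item[(a)] $\ell_k\ge8\ell_{k-1}/\eta_{k-1}$;
\item[(b)] for $n\ge N_k$, any random block of length $n$ over an $\ell_k$-grid fails to be $k$-safe with probability at most $e^{-c_kn}$;
\item[(c)] $\sum_{n\ge N_k}ne^{-c_kn/4}\le\min\{c_k/8,1/2\}$;
\item[(d)] $N_k\ge16\ell_k/\eta_k$.
\end{enumerate}

Only (b) needs justification. By Lemma \ref{ld} there is $c_k>0$ such that, for large $n$, any random block of length $n$ over an $\ell_k$-grid is $k$-bad with probability at most $e^{-2c_kn}$. Choose $\eta_k$ so small that, for every $n$, at most $e^{c_kn}$ blocks $B'\in\Lambda^n$ have at most $\eta_kn$ nonzero symbols. Adding a fixed $B'$ to a random block, symbol by symbol modulo $a$, gives a random block over the same grid. A union bound over $B'$ now gives (b), if $N_k$ is large. Note that all the parameters are fixed before any digit is chosen.

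Condition (c) has the following consequence.
\begin{enumerate}
\item[(L)] Consider independent random symbols at some integer positions. Suppose that to each of finitely many windows $W$, with $|W|\ge N_k$, there corresponds an event that depends only on the symbols in $W$ and has probability at most $e^{-c_k|W|/2}$. Then some choice of the symbols avoids all these events.
\end{enumerate}
Indeed, put $x_W=e^{-c_k|W|/4}$, which is at most $\frac12$. A window of length $n$ meets $n+n'-1\le nn'$ windows of length $n'$. Since $1-x\ge e^{-2x}$ on $[0,\frac12]$, for $|W|=n$ we get
$$
x_W\prod_{W'\cap W\neq\emptyset}(1-x_{W'})\ge x_W\exp\Bigl(-2n\sum_{n'\ge N_k}n'e^{-c_kn'/4}\Bigr)\ge e^{-c_kn/2},
$$
and the local lemma applies.

\medskip
We now select the positions to be patched. As $Y$ has no periodic points, for each $k\ge1$ there is a nonempty clopen set $O_k\subset Y$ whose first $2N_{k+1}$ images under $\sigma$ are pairwise disjoint. The \emph{$k$-markers} of $y\in Y$ are the integers $m$ with $\sigma^my\in O_k$. They form a $2N_{k+1}$-separated set. By minimality this set has bounded gaps, uniformly in $y$.

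If $m<m'$ run over the pairs of consecutive $k$-markers, the windows $(m-\ell_k,\,m'-\ell_k]$ partition $\Z$. Let $R_k(y)$ be the set which coincides with the residue class of $m$ modulo $\ell_k$ on each such window. Then $R_k(y)$ is $\ell_k$-separated. Its trace on any window of length at most $N_{k+1}$ is, after translation, an $\ell_k$-grid.

Positions of different levels may be close to one another, and we give priority to the higher level. For a fixed $k$ define sets $R_i^k(y)$, for $i=k,k-1,\dots,1$, by $R_k^k(y)=R_k(y)$ and
$$
R_i^k(y)=\bigl\{p\in R_i(y):|p-p'|\ge\ell_i\text{ for all }p'\in R_{i+1}^k(y)\cup\dots\cup R_k^k(y)\bigr\}.
$$
For each $i$, the union $R_i^k(y)\cup\dots\cup R_k^k(y)$ is $\ell_i$-separated, and hence $L$-separated.

Below we choose digits $d_i(y,p)\in\Lambda$ for all $p\in R_i(y)$. They will be \emph{local}, meaning that $d_i(y,p)$ is a continuous function of $\sigma^py$. Given $d_1,\dots,d_k$, let $\varphi_k(y)$ be the result of patching $y$ at every $p\in R_i^k(y)$ with the digit $d_i(y,p)$, for all $i\le k$. Let $\varphi_0(y)=y$. Each $\varphi_k$ is a code on $Y$, and $\pi\circ\varphi_k$ is the identity. We require:
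\begin{enumerate}
\item[(S)] for $k\ge1$ and $y\in Y$, every block of $\varphi_k(y)$ whose length lies in $[N_k,N_{k+1}]$ is $k$-safe.
\end{enumerate}

Suppose that $d_1,\dots,d_{k-1}$ have been chosen, and fix $y$. The symbols of $\varphi_k(y)$ outside $R_k(y)$ are already determined, and those on $R_k(y)$ are the digits $d_k(y,p)$. For the moment, let the latter be independent and uniform. For a window $W$ with $N_k\le|W|\le N_{k+1}$, let $E_W$ be the event that the block of $\varphi_k(y)$ on $W$ is not $k$-safe. By (b), $\P(E_W)\le e^{-c_k|W|}$.

To obtain local digits we apply (L) in two rounds, a device familiar from distributed algorithms for the local lemma \cite{FG}. For consecutive $k$-markers $m<m'$ let
$$
I_m=[m,\,m+N_{k+1}),\qquad I'_m=[m+N_{k+1},\,m').
$$
These intervals alternate, partition $\Z$ and have lengths at least $N_{k+1}$. So each of our windows $W$ meets at most one interval of each kind.

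In the first round we treat each $I_m$ separately. For $W$ meeting $I_m$, consider the event that the conditional probability of $E_W$, given the digits in $I_m$, exceeds $e^{-c_k|W|/2}$. This event depends only on the digits in $W\cap I_m$. By Markov's inequality its probability is at most $e^{-c_k|W|/2}$. By (L), some choice of the digits in $I_m$ avoids all these events. We take the lexicographically first such choice.

After the first round, every $E_W$ has probability at most $e^{-c_k|W|/2}$ with respect to the remaining digits. If $W$ lies inside some $I_m$, then $E_W$ is already decided, so it does not occur. Every other $W$ meets exactly one $I'_m$, and $E_W$ now depends only on the digits in $W\cap I'_m$. In the second round we apply (L) to each $I'_m$ separately, again taking the lexicographically first solution.

This gives (S). Each choice was made by a translation invariant rule, which reads $y$ within a bounded distance of the interval concerned. So $d_k$ is local, and the induction can continue.

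\medskip
We claim that later levels disturb the earlier ones only slightly:
\begin{enumerate}
\item[(D)] if $k'>k\ge0$ and $y\in Y$, then $\varphi_{k'}(y)$ and $\varphi_k(y)$ differ in at most $\eta_kn$ places of any window of length $n\ge N_k$.
\end{enumerate}
We omit $y$ from the notation. Let $S=R_{k+1}^{k'}\cup\dots\cup R_{k'}^{k'}$, which is an $\ell_{k+1}$-separated set. We show, by downward induction on $i\le k$, that $R_i^{k'}$ and $R_i^k$ agree at every $p$ whose distance from $S$ is at least $\ell_i+\dots+\ell_k$.

For $i=k$ this is immediate from the definitions. For $i<k$, let $p\in R_i$ be such a point. Whether $p$ is retained depends only on the retained positions of higher levels at distance less than $\ell_i$ from $p$. All integers this close to $p$ are at distance more than $\ell_{i+1}+\dots+\ell_k$ from $S$. So they do not belong to $S$, and by the inductive hypothesis the two selections agree on them. This completes the induction.

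A patch at $p$ covers only positions at distance less than $L=\ell_0$ from $p$. By (a), $\ell_0+\dots+\ell_k\le2\ell_k$. Hence $\varphi_{k'}(y)$ and $\varphi_k(y)$ can differ only at distance less than $2\ell_k$ from $S$. At most $n/\ell_{k+1}+2$ points of $S$ are this close to a window of length $n$. By (a) and (d), the latter of which also holds for $k=0$, the number of differences in the window is at most
$$
4\ell_k\Bigl(\frac n{\ell_{k+1}}+2\Bigr)\le\frac{\eta_kn}2+8\ell_k\le\eta_kn .
$$
This proves (D).

\medskip
It remains to pass to the limit. Let
$$
\Sigma'=\bigcap_{k\ge1}\ \overline{\bigcup_{k'\ge k}\varphi_{k'}(Y)} ,
$$
which is a nonempty subshift. Each $z\in\Sigma'$ is a limit of points $\varphi_{k_j}(y^{(j)})$ with $k_j\to\infty$ and $y^{(j)}\in Y$. By continuity of $\pi$, the points $y^{(j)}$ converge to $\pi(z)$, so $\pi(z)\in Y$. For a fixed $k$, the points $\varphi_k(y^{(j)})$ converge to $\varphi_k(\pi(z))$. Thus (D) implies:
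\begin{enumerate}
\item[(D$'$)] for $k\ge0$ and $z\in\Sigma'$, the sequences $z$ and $\varphi_k(\pi(z))$ differ in at most $\eta_kn$ places of any window of length $n\ge N_k$.
\end{enumerate}

Let $\nu$ be the invariant measure of $Y$, and let $\mu$ be any invariant probability measure on $\Sigma'$. Then $\pi_*\mu=\nu$. Integrating (D$'$) and using invariance, we get
$$
\mu\{z:z_i\ne\varphi_k(\pi(z))_i\}\le\eta_k\qquad(i\in\Z).
$$
Since $\eta_k\to0$, this has two consequences. First, $\mu$ is the weak-star limit of the measures $(\varphi_k)_*\nu$, so $\Sigma'$ is uniquely ergodic. Second, each coordinate of $z$ is $\mu$-almost everywhere a measurable function of $\pi(z)$, so $\pi$ is an isomorphism from $(\Sigma',\mu)$ onto $(Y,\nu)$.

Let $\Sigma$ be the support of $\mu$. Every nonempty closed invariant subset of $\Sigma'$ carries $\mu$ and therefore contains $\Sigma$. So $\Sigma$ is strictly ergodic, and $\pi(\Sigma)=Y$ by minimality of $Y$. This proves assertion (1). Assertion (2) is (D$'$) with $k=0$.

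Finally, fix a test $F=F^{(i)}$. Let $z\in\Sigma$, $k\ge i$ and $N_k\le n\le N_{k+1}$. By (S), the block of $\varphi_k(\pi(z))$ on $\{1,\dots,n\}$ is $k$-safe. By (D$'$), the block $z_1\dots z_n$ is therefore not $k$-bad. Together with \eqref{cont} this gives
$$
\sup_{z\in\Sigma}|F_n([z])|\le\frac1k+\frac{C_F}n\qquad(N_k\le n\le N_{k+1}).
$$
These ranges cover all large $n$. Hence $F_n\to0$ uniformly on $[\Sigma]$, which proves assertion (3).
\end{proof}

\end{document}
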